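# Stability of lattice phase boundaries and a derivation of the kinetic relation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the undamped Fermi–Pasta–Ulam chain with two quadratic wells and a small spinodal region. For every speed $c\in[\frac12,1)$ we prove that the subsonic phase transition wave selected by the causality principle exists and is asymptotically stable under localised perturbations. We then derive its kinetic relation from Newton's equations. A phase boundary that meets a macroscopic sound wave follows the continuum free boundary problem to within a bounded number of lattice sites. Finally, we show that perturbations of arbitrarily small energy can focus the emitted radiation and drive transformed bonds back to the spinodal region.

## 1. Introduction

The strains of a chain of bistable springs satisfy
$$\ddot r_j=\Delta\Phi'(r)_j,\qquad \Phi'(r)=r-\Psi'(r),\qquad \Delta p_j=p_{j+1}-2p_j+p_{j-1}.\tag{1.1}$$
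We use the potentials of Herrmann, Matthies, Schwetlick and Zimmer [HMSZ]. Either $\delta=0$ and $\Psi'=\operatorname{sgn}$, or $\delta>0$ and
$$\Psi\in C^2,\qquad \Psi'=\operatorname{sgn}\text{ outside }(-\delta,\delta),\qquad |\Psi''|\le K/\delta .$$

The continuum equation $r_{tt}=\Phi'(r)_{xx}$ does not determine the motion of a subsonic phase boundary. It is closed by a *kinetic relation* [AK], which is computed from the *causal* travelling waves of (1.1), those with no oscillations ahead of the interface. This procedure rests on two assumptions. The first is that these waves are stable. The second is that a boundary of varying speed obeys the relation computed at constant speed; see [TV2] for a discussion. We prove both.

### Previous results

The causal waves and their kinetic relation were computed by Fourier methods in [SCC, TV1]. Schwetlick and Zimmer [SZ1, SZ2] proved existence for $\delta=0$ and speeds close to the sound speed $1$. The paper [HMSZ] extended this to small $\delta>0$. These results concern steady motion.

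The closest dynamical results concern other settings.

- Friesecke and Pego [FP] proved asymptotic stability of small supersonic solitary waves, which outrun their radiation.
- Carpio [Ca] gave a comparison argument for the stability of fast kinks in a piecewise linear Frenkel–Kontorova chain, with asymptotic stability only in the presence of damping.
- Helmers and Herrmann [HH1, HH2] derived interface laws for diffusive bistable lattices.

To our knowledge, neither stability nor a kinetic relation for unsteady motion has been proved for subsonic phase boundaries in (1.1).

### New results

Fix $K$ and $c\in[\frac12,1)$. Put $T=1/c$ and define $\theta_c\in(0,\pi)$ by $\sin\theta_c=c\theta_c$. All statements below hold for $0\le\delta\le\delta_0$, with constants $\delta_0,\varepsilon_0,C>0$ that depend only on $c$ and $K$.

In Section 2 we construct, for $P$ near $T$, a causal wave $r_j(t)=W_P(t-jP)$ with $\operatorname{sgn}W_P(s)=\operatorname{sgn}s$. Our sign convention is opposite to that of [HMSZ]. The kinetic relation gives the strain ahead of the wave as a function of its speed:
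$$\mathcal K(1/P):=W_P(-\infty).$$

We place the origin of time midway between two transitions and set $R_j(t)=W_T(t-(j-\frac12)T)$. We perturb the strains by $\rho_j$ and the particle velocities by $\nu_j$:
$$r_j(0)=R_j(0)+\rho_j,\qquad \dot r_j(0)=\dot R_j(0)+\nu_{j+1}-\nu_j.\tag{1.2}$$
A solution has a *single interface* if the bonds $j=1,2,\dots$ cross $[-\delta,\delta]$ transversally, one after another, and no bond meets this interval at any other time. We then write $t_j$ for the zero of $r_j$, and put $t_0=-T/2$. For $\delta=0$, existence and uniqueness of the solution are part of the assertions.

**Theorem 1 (asymptotic stability).** *Let $\varepsilon:=\sum_j(1+|j|)^4(|\rho_j|+|\nu_j|)\le\varepsilon_0$. Then the solution has a single interface for all $t\ge0$, and*
$$\sup_{j,\;t\ge0}\big(|r_j-R_j|+|\dot r_j-\dot R_j|\big)+\sum_{j\ge1}|t_j-t_{j-1}-T|\le C\varepsilon .$$
*There is $\tau$ with $|\tau|\le C\varepsilon$ such that, for every $c'>\cos\theta_c$,*
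$$\sup_{j\ge c't}\big(|r_j(t)-R_j(t-\tau)|+|\dot r_j(t)-\dot R_j(t-\tau)|\big)\to0\qquad(t\to\infty).$$

Here $\cos\theta_c<c$ is the group velocity of the emitted radiation.

**Theorem 2 (the kinetic relation).** *Let $\|\rho\|_{H^2(\mathbb R)}+\|\nu\|_{H^2(\mathbb R)}\le\varepsilon_0$ and $\rho(0)=0$. For $N\in\mathbb N$ take $\rho_j=\rho(j/N)$ and $\nu_j=\nu((j-\frac12)/N)$. Then the solution has a single interface on $[0,N]$. There is a $C^{1,1}$ curve $X$, independent of $N$, such that*
$$|j-NX(t_j/N)|\le C\qquad\text{whenever }0\le t_j\le N.$$
*As $N\to\infty$, the functions $r_{\lfloor Nx\rfloor}(Nt)$ converge weak-$*$ in $L^\infty(\mathbb R\times[0,1])$ to a solution of*
$$\bar r_{tt}=\Phi'(\bar r)_{xx},\qquad \operatorname{sgn}\bar r=\operatorname{sgn}(X(t)-x),\qquad \bar r(X(t)+,t)=\mathcal K(\dot X(t)).\tag{1.3}$$

The condition $\rho(0)=0$ says that the initial data satisfy the kinetic relation. The change of speed is small but independent of $N$. For $\delta=0$ the driving force is $\bar r(X+)+\bar r(X-)$, and (1.3) gives the classical law
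$$\bar r(X+)+\bar r(X-)=\frac{2}{1-\theta\cot\theta},\qquad \dot X=\frac{\sin\theta}{\theta}.$$

**Theorem 3 (instability in the energy norm).** *There are finitely supported perturbations $(\rho^N,\nu^N)$, tending to $0$ in $\ell^p$ for every $p>1$, such that in each of the corresponding solutions a bond behind the interface returns to $[-\delta,\delta]$.*

Thus the norm in Theorem 1 cannot be replaced by any $\ell^p$ norm with $p>1$. The perturbations are smooth sound pulses, so the time restriction in Theorem 2 cannot be dropped either.

We do not treat anharmonic wells, large spinodal regions, large macroscopic data or non-causal waves.

### Method

Each transition emits a linear wave, so the dynamics reduces to a recursion for the times $t_j$. Such superpositions are also used in [Ca, HH1]. The difficulty here is that phonons of group velocity $c$ travel with the interface. As a result the memory kernel decays only like $n^{-1/2}$, and a change of speed is not a small perturbation of it. Proposition 4 overcomes this with a positive commutator estimate of Morawetz–Kato type.

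## 2. The travelling waves

### 2.1 Notation

For $P$ near $T$ put
$$e_{n,t}(\theta)=e^{2i(n\theta-t\sin\theta)},\qquad \phi_P(\theta)=2(\theta-P\sin\theta),\qquad \zeta_P=e^{i\phi_P}=e_{1,P}.$$
We drop the index when $P=T$. On $[0,\pi]$ the function $\phi$ decreases from $0$ to $-\alpha_*$ at $\theta_*=\arccos c$. It then increases through $\phi(\theta_c)=0$ to $2\pi$. Since $T\le2$, we have $\alpha_*\le2\sqrt3-2\pi/3<\pi/2$. Put $z_\pm=\zeta(\pm\theta_*)=e^{\mp i\alpha_*}$.

Let $\Gamma\subset\mathbb C/2\pi\mathbb Z$ be the graph over the real axis of a small, smooth, even function. We require that this function vanish on two short intervals around $\pm\theta_*$, called the *windows*, and have the sign of $\phi'$ elsewhere. Thus $\Gamma$ passes below $0$ and above $\pm\theta_c$ and $\pi$. We have
$$\operatorname{Im}\phi_P(\xi+iy)=2(y-P\cos\xi\sinh y).$$
Hence $|\zeta_P|<1$ at the non-real points of $\Gamma$ and between $\Gamma$ and the real axis. Also $\zeta_P\ne\pm1$ on $\Gamma$. Write
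$$\langle\psi\rangle=\frac1{2\pi}\int_\Gamma\psi\,d\theta,\qquad \|\psi\|=\|\psi\|_{C^4(\Gamma)},\qquad [y]=\sup_{\|\psi\|\le1}|\langle\psi y\rangle| .$$
We identify sequences with their generating functions, and put $k^\pm(z)=(1-z_\pm z)^{-1/2}$.

**Lemma 1.**

(a) *If $\psi$ vanishes within distance $\eta$ of $\pm\theta_*$, and $|P-T|$ is small depending on $\eta$, then $|\langle\psi\zeta_P^n\rangle|\le C_\eta\|\psi\|(1+n)^{-4}$ for $n\ge0$.*

(b) *There are constants $c_\pm\neq0$ such that, for $n\ge0$,*
$$\langle\psi\zeta^n\rangle=\sum_\pm c_\pm\psi(\pm\theta_*)k_n^\pm+O\big(\|\psi\|(1+n)^{-3/2}\big).$$

(c) *If $\theta_0\in\mathbb R$ and $\psi\in C^1_c(\theta_0-1,\theta_0+1)$, then for all real $n,t$,*
$$\Big|\int\frac{\psi\,e_{n,t}}{\theta-\theta_0\pm i0}\,d\theta\Big|\le C_{\theta_0}\|\psi\|_{C^1}.$$

*Proof.* Part (a) follows by integration by parts. Part (b) is stationary phase, since $k_n^\pm=z_\pm^n((\pi n)^{-1/2}+O(n^{-3/2}))$.

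For (c) we use the standard dyadic argument [St]. It suffices to bound $\mathrm{PV}\int e^{i(\lambda\xi+t\varphi(\xi))}d\xi/\xi$ over a small interval centred at $0$. Here $|\varphi|\le C|\xi|^l$ and $|\varphi''|\asymp|\xi|^{l-2}$, with $l=2$ or $3$. On $|\xi|\le|t|^{-1/l}$ we may omit $t\varphi$ at bounded cost, leaving a sine integral. On each larger dyadic interval $|\xi|\asymp\varrho$, van der Corput's lemma gives the summable bound $C(|t|\varrho^l)^{-1/2}$. ∎

On the half-strip $\Sigma=\{0<\operatorname{Re}\theta<\pi,\ \operatorname{Im}\theta>0\}$ we have $\operatorname{Im}\phi'>0$. Since $\Sigma$ is convex, $\phi$ is univalent there. Following the boundary gives
$$\phi(\Sigma)=\{\operatorname{Re}<0,\ \operatorname{Im}<0\}\cup(-\infty,-\alpha_*)\cup\{\operatorname{Re}<2\pi,\ \operatorname{Im}>0\}.\tag{2.1}$$

### 2.2 The case $\delta=0$

With $H_j=\frac12(1+\Psi'(r_j))$, equation (1.1) reads
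$$\ddot r=\Delta(r-2H).\tag{2.2}$$
The response to $H_n=1_{n=0}1_{t>0}$ is $2U_n$, where
$$U_n(t)=1_{t>0}\big(1_{n=0}-\langle e_{n,t}\rangle\big).$$
The functions $U_n$ and $\dot U_n$ are bounded and Lipschitz, uniformly in $n$.

Put $\kappa^0(P)=2\langle\zeta_P/(1-\zeta_P)\rangle$. For $n\in\mathbb Z$ and $|s|\le P$ define
$$W^0_P(s-nP)=\kappa^0(P)+2\cdot1_{n<0}-2\Big\langle\frac{e_{n,s}\zeta_P}{1-\zeta_P}\Big\rangle+2U_n(s).\tag{2.3}$$
The definitions agree on overlaps, because $e_{n-1,s-P}\zeta_P=e_{n,s}$. Hence $W^0_P(t-jP)$ solves (2.2) with $H_j=1_{t>jP}$, and $W_P^0(0)=0$. To obtain a solution of (1.1) we must check its sign. Set
$$B=\frac2{1-T\cos\theta_c},\qquad A=\frac1{1-c^2}-\frac B2 .$$

**Lemma 2.** *We have $W^0(-\infty)=\kappa^0(T)-\frac1{T-1}=-A\le-\frac35$ and*
$$W^0(s)+W^0(-s)=B\big(1-\cos(2c\theta_cs)\big).\tag{2.4}$$
*Moreover $\gamma:=(W^0)'(0)>0$, and $\operatorname{sgn}(s)W^0(s)$ has a positive lower bound outside every neighbourhood of $0$.*

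*Proof.* Substitute $\theta\to-\theta$ in the formula for $W^0(-s)$. Then $W^0(s)+W^0(-s)$ involves the difference of two integrals of one integrand, over $\Gamma$ and over $-\Gamma$. The residues at $0,\pi,\pm\theta_c$ give
$$W^0(s)+W^0(-s)=2\kappa^0+2-\frac1{T-1}-\frac1{T+1}-B\cos(2c\theta_cs).$$
Taking $s=0$ yields (2.4), together with
$$\kappa^0-\frac1{T-1}=-A,\qquad \kappa^0+2-\frac1{T+1}=A+B.\tag{2.5}$$

We have $\theta_c<1.9$. With $u=\theta_c^2$, the Taylor series of $\sin^2$ and $\cot$ give
$$1-c^2\le\tfrac u3\big(1-\tfrac{2u}{15}+\tfrac{u^2}{105}\big)\le\tfrac u3\big(1+\tfrac{2u}{15}\big)^{-1},$$
$$1-\theta_c\cot\theta_c\ge\tfrac u3\big(1+\tfrac u{15}+\tfrac{2u^2}{315}\big)\ge\tfrac u3\big(1-\tfrac u{15}\big)^{-1}.$$
Hence $A\ge\frac25+\frac15$.

Let $V(x)=-W^0(-Tx)$ for $x\ge0$. Write $x=n-s/T$ with $-T\le s\le0$. The integrand in (2.3) is then $e^{2ix\theta}e^{i\lambda\phi}/(1-e^{i\phi})$ with $\lambda=1+s/T\in[0,1]$. It is $O(e^{-2x\operatorname{Im}\theta})$ wherever $\operatorname{dist}(\phi,2\pi\mathbb Z)\ge1$. For $x>0$ we may therefore push $\Gamma$ to $+i\infty$ through indented horizontal lines.

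By (2.1), the poles crossed are $0$, the points $\theta_k=\xi_k+iy_k\in\Sigma$ with $\phi(\theta_k)=-2\pi k$ for $k\ge1$, and their mirror images $-\bar\theta_k$. They satisfy
$$0<\xi_k<\pi/2,\qquad T\sin\xi_k\cosh y_k=\xi_k+k\pi .$$
Since $(\xi+\pi)/\sin\xi>4.6$ and $T\le2$, we get $2\cosh y_k\ge4.6+(k-1)\pi$. This implies $e^{y_k}\ge k\pi+1.2$. Also
$$|1-T\cos\theta_k|^2\ge(T\sin\xi_k\sinh y_k)^2\ge(\xi_k+k\pi)^2-4\xi_k^2\ge k^2\pi^2.$$
Summing the residues, we obtain
$$|V(x)-A|\le\sum_{k\ge1}\frac{2e^{-2xy_k}}{|1-T\cos\theta_k|}\le D(x):=\sum_{k\ge1}\frac{2(k\pi+1.2)^{-2x}}{k\pi}.$$
By convexity, the terms with $k\ge4$ sum to at most $(3.5\pi)^{-2x}/(\pi x)$. Evaluating the first three terms gives
$$D(\tfrac13)<0.57,\qquad D(\tfrac23)<0.141,\qquad D(\tfrac43)<0.02 .$$
Thus $V(\infty)=A$, and $V\ge0.03$ on $[\frac13,\infty)$.

For $0<x\le\frac13$, equations (2.2) and (2.4) give
$$c^2V''+2V=V(1+x)-V(1-x)+2-\frac{4\sin^2((1-x)\theta_c)}{1-\theta_c\cot\theta_c}.$$
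The first difference on the right is at most $D(\frac23)+D(\frac43)<0.17$, because $D$ is convex. The last fraction decreases in $\theta_c$, as one sees by dividing numerator and denominator by $\theta_c^2$. At $\theta_c=1.9$ it is smallest for $x=0$, where it exceeds $2.17$. Hence $c^2V''+2V<0$.

Since $2T^2<9\pi^2$, the maximum principle gives $V\ge0$ on $[0,\frac13]$. So $V$ is concave there, and $V(x)\ge3xV(\frac13)$. Finally, (2.4) gives $W^0(Tx)\ge V(x)$. ∎

The identities in this proof hold for all $P$ near $T$, and the sign properties persist by continuity.

### 2.3 Absence of unstable modes

Define
$$b=-\frac{2i\sin\theta\;\zeta}{1-\zeta},\qquad E(z)=-\sum_{n\ge0}\langle b\zeta^n\rangle z^n=-\Big\langle\frac b{1-z\zeta}\Big\rangle,\qquad \Lambda=\frac1{k^+k^-}.$$
The function $E$ is the symbol of the linearised recursion for the transition times. Note that $(\kappa^0)'(T)=-2E(1)$. Let $\mathcal A$ be the algebra of power series with summable coefficients.

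**Lemma 3.** *$\Lambda E$ is an invertible element of $\mathcal A$, and $E(1)>0$.*

*Proof.* By Lemma 1(b), $\Lambda E$ belongs to $\mathcal A$ and does not vanish at $z_\pm$. By Wiener's lemma, it suffices to show that $E$ has no zero in the rest of the closed unit disc.

Put $h=\sin\theta/\phi'$. On the real axis, away from its poles,
$$h'=\frac{\cos\theta-T}{2(1-T\cos\theta)^2}<0 .$$
Regard $h$ as a function of $\phi$, and call it $h_1$ on the branch $(0,\theta_*)$ and $h_2$ on $(\theta_*,\pi)$. Then $h_1<0$, while $h_2$ is positive and decreasing.

We have $(1-z)E=E(0)-\sum_{n\ge1}a_nz^n$, where
$$a_n=-\frac2\pi\int_0^\pi\sin\theta\sin n\phi\,d\theta=\frac2\pi\int_0^\pi g(\alpha)\sin n\alpha\,d\alpha,$$
$$g(\alpha)=1_{\alpha<\alpha_*}\big(h_2(-\alpha)-h_1(-\alpha)\big)-h_2(\alpha)+h_2(2\pi-\alpha).$$
Thus $g>0$ on $(0,\alpha_*)$ and $g<0$ on $(\alpha_*,\pi)$. Also $g(0)=0$ and $g'(0)>0$.

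At $z=e^{i\alpha}$ the imaginary part of $(1-z)E$ is $-g(\alpha)$. So $E(1)=g'(0)>0$, and $E$ has no zeros on the unit circle except possibly at $-1$.

Let $p_\alpha(z)=1-2z\cos\alpha+z^2$. Then $\sum_n z^n\sin n\alpha=z\sin\alpha/p_\alpha(z)$. Letting $z\to1$ gives $E(0)=\frac1\pi\int_0^\pi g\cot\frac\alpha2\,d\alpha$. Therefore, for $|z|<1$,
$$\frac{p_{\alpha_*}(z)E(z)}{1-z}=E(0)+\frac2\pi\int_0^\pi g(\alpha)(\cos\alpha-\cos\alpha_*)\cot\frac\alpha2\;\frac z{p_\alpha(z)}\,d\alpha .$$
The weight multiplying $z/p_\alpha(z)$ is positive. The imaginary part of $z/p_\alpha(z)$ has the sign of $\operatorname{Im}z$, so $E$ has no non-real zeros. Moreover $z/p_\alpha(z)$ increases on $(-1,1)$, so it only remains to prove $E(-1)>0$.

We have
$$E(-1)=-\frac1\pi\operatorname{Re}\int\frac{\sin\theta}{\sin\phi}\,d\theta,$$
where the integral is over the part of $\Gamma$ with $0\le\operatorname{Re}\theta\le\pi$. The integrand is real on the lines $\operatorname{Re}\theta=0,\pi$, and has real residues at its real poles. By (2.1) and $\alpha_*<\pi/2$, we may therefore move the path to the preimage in $\Sigma$ of the line $\phi=-\pi/2+i\eta$. This gives
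$$E(-1)=\frac1\pi\int_{\mathbb R}\frac{-\operatorname{Im}h}{\cosh\eta}\,d\eta,\qquad -\operatorname{Im}h(\xi+iy)=\frac{\sinh y\,(T\cosh y-\cos\xi)}{2|1-T\cos\theta|^2}>0 .\qquad∎$$

### 2.4 The case $\delta>0$

We adapt the contraction argument of [HMSZ]. Put $a=2\delta/\gamma$ and
$$\mathcal W=\{w\in C^1[-a,a]:\ w(0)=0,\ w'\ge\gamma/2\}.$$
For $w\in\mathcal W$, the measure $\mu[w]=\frac12\,d\Psi'(w)$ has mass $1$ and total variation at most $K$. If $\psi$ is Lipschitz, integration by parts gives
$$\Big|\int\psi\,d(\mu[w_1]-\mu[w_2])\Big|\le C\delta\operatorname{Lip}(\psi)\,\|w_1'-w_2'\|_\infty .\tag{2.6}$$
Hence $w\mapsto W^0_P*\mu[w]-(W_P^0*\mu[w])(0)$ is a contraction of $\mathcal W$. Its fixed point is Lipschitz in $P$. Let $\mu^P$ be the corresponding measure, and set
$$\kappa(P)=\kappa^0(P)-(W^0_P*\mu^P)(0),\qquad W_P=W_P^0*\mu^P+\kappa(P)-\kappa^0(P).$$
Then $W_P=W_P^0+O(\delta)$ in $C^1(\mathbb R)$. By Lemma 2, $\pm W_P(s)>\delta$ for $\pm s>a$. So $W_P(t-jP)$ solves (1.1), and
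$$\mathcal K(1/P)=\kappa(P)-\frac1{P-1}.\tag{2.7}$$

By (2.6) and $W_P^0(0)=0$, the function $\kappa-\kappa^0$ has Lipschitz constant $O(\delta)$. Since $(\kappa^0)'(T)<0$, the function $\kappa$ is bi-Lipschitz near $T$.

Write $\hat\mu=\int e_{0,-s}\,d\mu(s)$ and $u^P=\hat\mu^P\zeta_P/(1-\zeta_P)$. Formula (2.3) becomes
$$W_P(s-nP)=\kappa(P)+2\cdot1_{n<0}-2\langle e_{n,s}u^P\rangle+2(U_n*\mu^P)(s),\qquad|s|\le P-a.\tag{2.8}$$
When $\delta=0$, all measures $\mu$ below are the Dirac mass at $0$.

## 3. The main linear estimate

**Proposition 4.** *There are $\varepsilon_1,C>0$, independent of $M$, with the following property. Let $d_m\in\mathbb C$, $y_0=0$ and*
$$y_m=\zeta_{T_m}y_{m-1}+G_m,\qquad G_m=d_mb+F_m\qquad(1\le m\le M).$$
*Assume one of the following:*

- *$p=1$ and $\sum|T_m-T|\le\varepsilon_1$;*
- *$p=2$ and $|T_1-T|+\sum|T_{m+1}-T_m|\le\varepsilon_1$.*

*Then*
$$\|d\|_p+\|[y]\|_p\le C\big(\|\langle y\rangle\|_p+\|F\|_p\big).$$

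Here $\|\cdot\|_p$ is the $\ell^p$ norm over $1\le m\le M$, with $F_m$ and $G_m$ measured in $C^4(\Gamma)$.

### 3.1 Proof for $p=1$

We first note a multiplier property. For a sequence $\lambda$ of bounded variation,
$$(\lambda_nk_n^\pm)_{n\ge0}=k^\pm*x\quad\text{with}\quad\|x\|_1\le|\lambda_0|+\operatorname{Var}\lambda .\tag{3.1}$$
It suffices to check this for $\lambda_n=1_{n\ge n_0}$, with $z_\pm$ replaced by $1$. Then $x(z)=1-(1-z)^{1/2}\sum_{n<n_0}k_nz^n$. Its coefficients vanish below $n_0$, are nonnegative from $n_0$ on, and sum to $1$. This proves (3.1).

Put $\tau_m=\sum_{l\le m}(T_l-T)$, so that $\operatorname{Var}\tau\le\varepsilon_1$. Then
$$y_m=\sum_{l\le m}\zeta^{m-l}e_{0,\tau_m-\tau_l}G_l,$$
$$\langle y_m\rangle+(E*d)_m=\sum_{l\le m}\Big\langle\zeta^{m-l}\big((e_{0,\tau_m-\tau_l}-1)d_lb+e_{0,\tau_m-\tau_l}F_l\big)\Big\rangle .$$
Apply Lemma 1(b) and (3.1) for each $l$. The right side takes the form $k^+*x^++k^-*x^-+x^0$, where the three sequences $x$ have $\ell^1$ norms at most $C(\varepsilon_1\|d\|_1+\|F\|_1)$. Convolve with $\Lambda$, and use $\Lambda,\Lambda k^\pm\in\mathcal A$ and Lemma 3. For small $\varepsilon_1$ this gives the bound on $d$.

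The same two facts give
$$\langle\psi y_m\rangle=\sum_\pm\psi(\pm\theta_*)Z_m^\pm+O(\|\psi\|\varrho_m),\qquad \|\varrho\|_1+\|(1-z_\pm z)Z^\pm\|_1\le C\|G\|_1 .$$
Taking $\psi=1$ bounds $Z^++Z^-$ in $\ell^1$. So both $(1-z_+z)Z^\pm$ and $(1-z_-z)Z^\pm$ are bounded by $C(\|G\|_1+\|\langle y\rangle\|_1)$. Since $z_+\ne z_-$, the same bound holds for $Z^\pm$, and hence for $[y]$. ∎

### 3.2 Proof for $p=2$

Let $\chi_\pm$ be real cutoffs, equal to $1$ near $\pm\theta_*$ and supported in the windows within distance $\eta$ of these points. We fix $\eta$ in Step 1 and take $\varepsilon_1\ll\eta$.

A product $\zeta_{T_m}\cdots\zeta_{T_{l+1}}$ equals $\zeta_P^{m-l}$ with $|P-T|\le\varepsilon_1$. So Lemma 1(a) gives
$$\|[(1-\chi_+-\chi_-)y]\|_2\le C\|G\|_2 .\tag{3.2}$$
We treat $\chi=\chi_+$; the other window is symmetric.

**Step 1: a commutator inequality.** Let $|P-T|\le\varepsilon_1$, $\xi=\theta-\arccos(1/P)$ and $\ell\ge1/\eta$. Put $\sigma(x)=x/(\ell+|x|)$. For $v$ supported in $\operatorname{supp}\chi$ define
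$$q(x)=\int ve^{i\xi x}d\theta,\qquad \mathcal M_P(v)=2\operatorname{Im}\int\sigma q'\bar q\,dx,$$
$$\mathcal N(q)^2=\int\sigma'\Big(|q'|^2+\frac{|q|^2}{(\ell+|x|)^2}\Big)dx .$$
Note that $|q|$ does not depend on $P$. We claim that, uniformly in $\ell$,
$$\mathcal M_P(v)-\mathcal M_P(\zeta_Pv)\ge C^{-1}\mathcal N(q)^2-C\ell^{-2}|q(0)|^2 .\tag{3.3}$$

The left side is the integral of $v(\theta_1)\overline{v(\theta_2)}$ against the kernel
$$(\xi_1+\xi_2)\,\frac{e^{i(\phi_P(\theta_1)-\phi_P(\theta_2))}-1}{i(\xi_1-\xi_2)}\int\sigma'(x)e^{i(\xi_1-\xi_2)x}dx .$$
By Taylor's formula, the factor in front of the integral is
$$\sqrt{P^2-1}\,(\xi_1+\xi_2)^2+\xi_1^2s_1+\xi_1\xi_2s_2+\xi_2^2s_3,$$
with smooth functions $s_i(\xi_1,\xi_2)$ that vanish at the origin.

The term $(\xi_1+\xi_2)^2$ contributes $\int(4\sigma'|q'|^2-\sigma'''|q|^2)$. Here $\sigma'''$ is $6\sigma'(\ell+|x|)^{-2}$ minus a point mass $4\ell^{-2}$ at $0$. Expanding $\int\sigma'\big|q'-\frac{3\operatorname{sgn}x}{2(\ell+|x|)}q\big|^2\ge0$ gives the Hardy inequality
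$$\int\sigma'|q'|^2\ge\frac94\int\frac{\sigma'|q|^2}{(\ell+|x|)^2}-3\ell^{-2}|q(0)|^2 .$$
So this contribution is at least $\frac34\mathcal N^2-5\ell^{-2}|q(0)|^2$.

For the other terms, cut off $s_i$ at scale $\eta$ and write it as $\iint e^{i(\xi_1x_1-\xi_2x_2)}\check s_i\,dx_1dx_2$. By scaling,
$$\iint(1+\eta|x_1|)^2(1+\eta|x_2|)^2|\check s_i|\,dx_1dx_2\le C\eta .$$
Let $q_i=q(\cdot+x_i)$. After at most one integration by parts, these terms are superpositions of $\int\sigma'q_1'\bar q_2'$, $\int\sigma''q_1'\bar q_2$ and $\int\sigma''q_1\bar q_2'$. We have $|\sigma''|\le2\sigma'/(\ell+|x|)$ and $\mathcal N(q_i)\le(1+|x_i|/\ell)^2\mathcal N(q)$. Hence they total at most $C\eta\,\mathcal N^2$. Fixing $\eta$ small proves (3.3).

**Step 2: an a priori bound.** From now on $\xi=\theta-\theta_*$. Put $v_m=\chi y_m$, with transform $q_m$, and let
$$Z^2=\sum_m\int(1+|x|)^{-4}|q_m|^2dx .$$
Since $|\zeta_{T_m}|=1$ in the window,
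$$|v_m|^2-|v_{m-1}|^2=2\operatorname{Re}(v_m\chi\bar G_m)-|\chi G_m|^2 .\tag{3.4}$$
Hence $\max_m\|v_m\|_{L^2}^2\le CZ\|G\|_2$.

We have $|\mathcal M_P(v)-\mathcal M_{P'}(v)|\le C|P-P'|\,\|v\|^2_{L^2}$. Since $|\sigma|\le|x|/\ell$ and $\sigma'\le1/\ell$, we also have
$$\sum_m|\mathcal M_{T_m}(v_m)-\mathcal M_{T_m}(v_m-\chi G_m)|\le C\ell^{-1}\|G\|_2(Z+\|G\|_2).$$
Now sum (3.3) with $P=T_m$ and $v=v_{m-1}$. Bounding the one remaining term $m=M$ by $C\ell^{-3}\|v_M\|_{L^2}^2$, we get
$$\begin{aligned}\sum_m\int\frac{\ell\,|q_m|^2}{(\ell+|x|)^4}dx\le C\Big(&\ell^{-2}\|\langle\chi y\rangle\|_2^2+\|v_M\|_{L^2}\|\xi v_M\|_{L^2}\\&+(\varepsilon_1+\ell^{-1})\|G\|_2(Z+\|G\|_2)\Big).\end{aligned}\tag{3.5}$$
With $\ell=1/\eta$ this gives $Z\le C(\|\langle\chi y\rangle\|_2+\|G\|_2)$. Together with (3.2),
$$\|[y]\|_2\le C(\mathcal D+\|F\|_2),\qquad\mathcal D:=\|d\|_2+\sum_\pm\|\langle\chi_\pm y\rangle\|_2 .\tag{3.6}$$

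**Step 3: a limiting problem.** It remains to prove $\mathcal D\le C(\|\langle y\rangle\|_2+\|F\|_2)$ for small $\varepsilon_1$. If this fails, there is a sequence of examples with $\mathcal D=1$ and $\varepsilon_1+\|\langle y\rangle\|_2+\|F\|_2\to0$.

Let $\mathcal H$ be an ultraproduct of the spaces $\ell^2\{1,\dots,M\}$ along this sequence. It is the Hilbert space of bounded sequences of vectors, with inner products defined by limits along a free ultrafilter, modulo null vectors. The shift $(x_m)\mapsto(x_{m-1})$, with $x_0=0$, induces an operator $S$ on $\mathcal H$ with $\|S\|\le1$.

Write $d$ and $Y(\psi)$ for the classes of $(d_m)$ and $(\langle\psi y_m\rangle)$. By (3.6), $\|Y(\psi)\|_{\mathcal H}\le C\|\psi\|$. The recursion gives
$$Y(\psi)=SY(\zeta\psi)+\langle\psi b\rangle d,\qquad Y(1)=0.\tag{3.7}$$
If $\psi$ vanishes near $\pm\theta_*$, Lemma 1(a) and dominated convergence give
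$$Y(\psi)=\sum_{n\ge0}\langle\psi b\zeta^n\rangle S^nd .\tag{3.8}$$
By Lemma 1(b) and approximation in $C^4$, this extends to smooth $\psi$ that vanish to order six at $\pm\theta_*$.

Take $\psi=(\zeta-z_+)^3(\zeta-z_-)^3=\sum_{n=0}^6\pi_n\zeta^n$. By (3.7),
$$S^6Y(\psi)=-\sum_n\pi_nS^{6-n}\sum_{l<n}\langle b\zeta^l\rangle S^ld .$$
By (3.8), the same vector equals $\Pi(S)d$, where
$$\Pi(z)=\sum_n\pi_nz^{6-n}\sum_{l\ge n}\langle b\zeta^l\rangle z^l\in\mathcal A .$$
Subtracting gives $(\Lambda^6E)(S)d=0$. Since $1/E=\Lambda/(\Lambda E)\in\mathcal A$, it follows that
$$(1-z_+S)^3(1-z_-S)^3d=0 .$$
For an operator of norm at most one, the eigenspaces of unimodular eigenvalues are reducing and mutually orthogonal. So $d=d^++d^-$ with $d^\pm=Q_\pm d$, where $Q_\pm$ is the orthogonal projection onto $\ker(1-z_\pm S)$.

Applying $Q_\pm$ to (3.7) gives $Q_\pm Y((1-\bar z_\pm\zeta)\psi)=\langle\psi b\rangle d^\pm$. Both functions $\xi^2/(1-\bar z_\pm\zeta)$ are smooth on $\operatorname{supp}\chi$. Hence
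$$Q_\pm Y(\xi^2\chi\psi)=\Big\langle\frac{\xi^2\chi\psi\,b}{1-\bar z_\pm\zeta}\Big\rangle d^\pm .\tag{3.9}$$

**Step 4: the contradiction.** Multiply (3.4) by $\xi^2$, integrate, and sum over $m$. By (3.9),
$$\lim\frac{\|\xi v_M\|_{L^2}^2}{2\pi}=\sum_\pm\Big\langle\xi^2\chi^2|b|^2\Big(2\operatorname{Re}\frac1{1-\bar z_\pm\zeta}-1\Big)\Big\rangle\|d^\pm\|_{\mathcal H}^2=0,$$
because $|\zeta|=1$ in the window.

Put $\mathbf q(x)=Q_+Y(\chi e^{i\xi x})$. Passing to the limit in (3.5) now gives
$$\int_{-\ell}^\ell\|\mathbf q(x)\|_{\mathcal H}^2\,dx\le C\ell^2\qquad\text{for all }\ell\ge1/\eta .$$
The limit may be taken inside this integral because the integrands are equicontinuous on compact sets, by (3.6).

On the other hand, (3.9) gives $-\mathbf q''=\langle\psi_0e^{i\xi x}\rangle d^+$, where $\psi_0=\xi^2\chi b/(1-\bar z_+\zeta)$ and $\psi_0(\theta_*)\neq0$. Test this equation against $\varrho(x/\ell)$, with $\varrho\in C_c^\infty(-1,1)$ and $\varrho(0)=1$. The left side is $O(\ell^{-1/2})$, while the right side tends to $\psi_0(\theta_*)d^+$. So $d^+=0$. The other window gives $d^-=0$.

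With $d=0$, equations (3.7) and (3.8) give
$$Y(\chi_+)+Y(\chi_-)=0,\qquad(1-z_\pm S)^3Y(\chi_\pm)=S^3Y\big((\zeta-z_\pm)^3\chi_\pm\big)=0 .$$
Since $z_+\ne z_-$, both $Y(\chi_\pm)$ vanish. This contradicts $\mathcal D=1$. ∎

## 4. Construction of the transition times

Let $f$ solve $\ddot f=\Delta f$ with $f_j(0)=\rho_j$ and $\dot f_j(0)=\nu_{j+1}-\nu_j$. We consider two cases, with $\varepsilon$ small.

**(L) Localised.** Here $f_j(t)=\frac1{2\pi}\int_{-\pi}^\pi\hat f\,e_{j,t}\,d\theta$, with $\hat f$ periodic and $\|\hat f\|_{C^4}\le\varepsilon$. Put $M=\infty$, $p=1$ and $\lambda_m=\varepsilon m^{-4}$.

**(S) Slowly varying.** Here $f_0(0)=0$ and $\sup|f|\le\varepsilon$. There are $M<\infty$ and numbers $\lambda_m$ with $\sqrt M\|\lambda\|_2\le\varepsilon$ and
$$|\dot f_m|+|f_m-f_{m-1}|\le\lambda_m\qquad(1\le m\le M,\ 0\le t\le3M).$$
Put $p=2$.

For $m\le0$ let $t_m=(m-\frac12)T$ and $\mu_m=\mu^T$. For $m\ge1$ we seek times $t_m$ and profiles $w_m\in\mathcal W$. Put
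$$\mu_m=\mu[w_m],\qquad T_m=t_m-t_{m-1},\qquad H_m(t)=\mu_m\big((-\infty,t-t_m]\big),$$
and $H_m=0$ for $m>M$. The *formal solution* $r$ is the solution of the linear equation (2.2) with this $H$ and the data (1.2).

By (2.8) and superposition, for $t\ge0$ with $t_{m-1}+a\le t\le t_{m+1}-a$,
$$r_j(t)=\kappa(T)+f_j(t)+2\cdot1_{j<m}-2\langle e_{j-m,t-t_m}u_m\rangle+2(U_{j-m}*\mu_m)(t-t_m),\tag{4.1}$$
where
$$u_0=u^T,\qquad u_m=\zeta_{T_m}(u_{m-1}+\hat\mu_{m-1}).$$
We impose the conditions
$$r_m(t_m+s)=w_m(s)\qquad(|s|\le a).\tag{4.2}$$
For $\delta=0$ this just means $r_m(t_m)=0$.

In case (L), and for $m\le0$, put $P_m=T$. In case (S) define $P_m$ by
$$\kappa(P_m)=\kappa(T)+f_m(t_m).\tag{4.3}$$
In both cases $|P_m-P_{m-1}|\le C\lambda_m$. Set
$$d_m=T_m-P_m,\qquad y_m=u_m-u^{P_m},\qquad\omega_m=\sup_{|s|\le a}|w_m'-W_{P_m}'|,$$
with $\omega_m=0$ if $\delta=0$ or $m\le0$.

**Proposition 5.** *For small $\varepsilon$ and $\delta$, the equations (4.2) have a solution for $1\le m\le M$ with*
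$$\sum_m(|d_m|+\omega_m)+\sup_m[y_m]\le C\varepsilon .\tag{4.4}$$

*Proof.* Suppose the solution has been constructed, and satisfies (4.4), up to index $n-1$. Put
$$h(t)=\kappa(T)+f_n(t)-2\langle e_{1,t-t_{n-1}}(u_{n-1}+\hat\mu_{n-1})\rangle .$$
For small $|s|$, the function $h(t_{n-1}+T+s)$ is $O(\varepsilon+\delta)$-close in $C^1$ to $W^0(s)-2U_0(s)$. The latter vanishes at $0$ with slope $\gamma$.

For each $t$ near $t_{n-1}+T$, estimate (2.6) and the contraction principle give $w\in\mathcal W$ with $w'=h'(t+\cdot)+2\dot U_0*\mu[w]$. This $w$ depends continuously on $t$. By the intermediate value theorem we can choose $t=t_n$ with $h(t_n)+2(U_0*\mu[w])(0)=0$. This solves (4.2) at index $n$, and $T_n-T=O(\varepsilon+\delta)$. So the hypothesis of Proposition 4 holds up to index $n$.

We have $y_m=\zeta_{T_m}y_{m-1}+G_m$, where
$$G_m=(e_{0,d_m}-1)u^{P_m}+\zeta_{T_m}\big(\hat\mu_{m-1}-\hat\mu^{P_m}+u^{P_{m-1}}-u^{P_m}\big).\tag{4.5}$$
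By (2.6), $G_m=d_mb+F_m$ with
$$\|F_m\|\le O(\varepsilon+\delta)|d_m|+C\delta\omega_{m-1}+C\lambda_m .$$
Subtracting (2.8) from (4.1) gives, with $s=t-t_m$,
$$\begin{aligned}r_j(t)-W_{P_m}\big(s-(j-m)P_m\big)={}&f_j(t)+\kappa(T)-\kappa(P_m)-2\langle e_{j-m,s}y_m\rangle\\&+2\big(U_{j-m}*(\mu_m-\mu^{P_m})\big)(s).\end{aligned}\tag{4.6}$$

In case (S) put $\tilde y=y$. In case (L) put $\tilde y_m=y_m-\frac12e_{m,t_m}(\chi_++\chi_-)\hat f$. This satisfies the same recursion as $y_m$, and its initial value can be absorbed into $F_1$. By non-stationary phase, the remaining part of $f_m(t_m+s)$ is $O(\lambda_m)$ together with its time derivative.

In both cases, evaluating (4.6) and its derivative at $j=m$ gives
$$|\langle\tilde y_m\rangle|\le C(\delta\omega_m+\lambda_m),\qquad\omega_m\le C([\tilde y_m]+\delta\omega_m+\lambda_m).$$
Apply Proposition 4 and absorb the small terms. We obtain
$$\|d\|_p+\|\omega\|_p+\|[\tilde y]\|_p\le C\|\lambda\|_p .$$
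For small $\varepsilon+\delta$, this $C$ does not depend on the constant in the induction hypothesis. Estimate (4.4) follows up to index $n$, using Cauchy–Schwarz when $p=2$. ∎

The formal solution solves (1.1) as long as
$$\pm r_j(t)>\delta\quad\text{whenever}\quad\pm(t-t_j)>a,\tag{4.7}$$
where $t_j=\infty$ for $j>M$.

It is then the only solution in $C^1([0,t];\ell^\infty)$. For $\delta>0$ this is standard. For $\delta=0$, at each instant all bonds except at most one are bounded away from $0$, and that one has positive velocity. A solution that agrees with $r$ up to this instant therefore has the same $H$ for a short further time, and so continues to agree with $r$.

From now on, given $t\ge0$, let $t_m$ be the transition time nearest to $t$. By (4.4) and (4.6), for each fixed $\ell_0$,
$$r_j(t)=W^0\big(t-t_m-(j-m)T\big)+O_{\ell_0}(\varepsilon+\delta)\qquad(|j-m|\le\ell_0).\tag{4.8}$$
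For $j=m\ge1$ the same holds for the time derivative. By Lemma 2 and $r_m(t_m)=0$, condition (4.7) therefore holds for $|j-m|\le\ell_0$, once $\varepsilon+\delta$ is small depending on $\ell_0$.

## 5. Proof of Theorem 1

We are in case (L), with $\hat f=\sum_k(\rho_k-\nu_ke^{i\theta})e^{-2ik\theta}$. Put $\tau_m=\sum_{k=1}^md_k$ and $\tau=\lim\tau_m$. Then (4.6) reads
$$r_j(t)-R_j(t-\tau_m)=f_j(t)-2\sum_{k=1}^m\langle e_{j-k,t-t_k}G_k\rangle+O(\delta\omega_m).\tag{5.1}$$
By (4.5), $G_k$ is meromorphic, and its only poles near the real axis are simple poles at $\pm\theta_c$. Moving $\Gamma$ to the real axis and using Lemma 1(c), we get
$$\sup_{n,s}|\langle e_{n,s}G_k\rangle|\le C(|d_k|+\omega_{k-1}).\tag{5.2}$$
Hence $r-R=O(\varepsilon)$ uniformly in $j$ and $t$. The same holds for $\dot r-\dot R$, since differentiation only inserts a factor $-2i\sin\theta$. With Lemma 2 and (4.8), this proves (4.7) and the first assertion.

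Now fix $k$, and let $t\to\infty$ with $j\ge c't$. Deform $\Gamma$ to the real axis, except for small arcs above $\pm\theta_c$. On these arcs $|e_{j-k,t-t_k}|\le\exp(-\mathrm{const}\cdot t\operatorname{Im}\theta)$, because $c'>\cos\theta_c$. The real segments contribute $O(t^{-1/3})$ by van der Corput's lemma, and so does $f$.

Thus each term in (5.1) tends to $0$, uniformly in $j\ge c't$. Dominated convergence, with the bound (5.2), finishes the proof for $r$. The argument for $\dot r$ is the same. ∎

## 6. The radiation field and the proofs of Theorems 2 and 3

### 6.1 The far field

Consider case (S), with $0\le t\le t_M$. Put $\ell=|j-m|$. We write $o(1)$ for quantities that tend to zero uniformly as $\varepsilon+\delta+1/\ell\to0$.

Move $\Gamma$ to the real axis in (4.1). There $u_m=\sum_{k<m}e_{m-k,t_m-t_k}\hat\mu_k$ in the sense of distributions. Let $\beta$ be an even cutoff, equal to $1$ near $\pm\theta_c$, whose support is two short intervals. Write
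$$(1-\beta)u_m=(1-\beta)u^{P_m}+\sum_{k=1}^me_{m-k,t_m-t_k}(1-\beta)G_k .$$
By (4.5), $\sin\theta\,(1-\beta)G_k=O(|d_k|+\omega_{k-1}+\lambda_k)$ in $C^1$. So Lemma 1(c) shows that the sum contributes $O(\varepsilon)$ to (4.1). In the first term, only the poles at $0$ and $\pi$ contribute as $\ell\to\infty$. Using (2.5), we find
$$r_j(t)=-\frac2\pi\operatorname{Re}\mathcal S+o(1)+\begin{cases}-A,&j>m,\\A+B,&j<m,\end{cases}\tag{6.1}$$
where
$$\mathcal S=\sum_{k<m}\int_0^\pi\beta\,\hat\mu_k\,e_{j-k,t-t_k}\,d\theta .$$

Let $P(k)$ be the piecewise linear interpolant of the $P_k$, and put
$$\bar t(k)=t_0+\int_0^kP,\qquad s(k)=t-\bar t(k).$$
Then $s(k)\asymp m-k$ for $k\le m-1$. By (4.4), the sequence $t_k-\bar t(k)$ has total variation $O(\varepsilon)$. So the amplitudes $\beta_k=\beta\hat\mu_ke_{0,\bar t(k)-t_k}$ equal $\beta+o(1)$ in $C^4$, and have bounded variation in $k$.

Define $\vartheta(k)$ by $\cos\vartheta=(j-k)/s$. Let $I$ be the set of real $k\le m-1$ with $\vartheta(k)\in\operatorname{supp}\beta$. Apply stationary phase in $\theta$. The errors are $O((\ell+m-k)^{-3/2})$, so
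$$\mathcal S=\sum_{k\in I\cap\mathbb Z}\Big(\frac\pi{s\sin\vartheta}\Big)^{1/2}\beta_k(\vartheta)\,e^{i(\Xi(k)+\pi/4)}+O(\ell^{-1/2}),\tag{6.2}$$
where $\Xi=2((j-k)\vartheta-s\sin\vartheta)$.

On $I$ we have $m-j=s\,(c-\cos\vartheta+o(1))+O(1)$, and $c-\cos\vartheta$ is bounded below by a positive constant. So for $j>m$ and large $\ell$ the set $I$ is empty, and
$$r_j(t)=-A+o(1)\qquad(j>m).\tag{6.3}$$

For $j<m$ we have $s\asymp\ell$ on $I$, and $\vartheta'=(1-P\cos\vartheta)/(s\sin\vartheta)>0$. Hence $I$ is an interval. Differentiation gives
$$\Xi'=-\phi_P(\vartheta),\qquad\Xi''=-\frac{2(1-P\cos\vartheta)^2}{s\sin\vartheta}\,J,\qquad J=1-\frac{s\,P'\sin^2\vartheta}{(1-P\cos\vartheta)^2}.$$
The function $\Xi'$ has a zero $k_0\in I$, and $\vartheta(k_0)=\theta_c+o(1)$. The factor $J$ measures the spreading of the emitted rays.

**Lemma 6.** *Let $j<m$, and fix $J_0>0$. Suppose that $J$ lies between two fixed positive constants on $I$. Suppose also that, for every fixed $L$, we have $J=J_0+o(1)$ on $|k-k_0|\le L\sqrt\ell$. Then*
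$$r_j(t)=A+B-BJ_0^{-1/2}\cos\Xi(k_0)+o(1).$$

*Proof.* The amplitude in (6.2) has supremum and total variation $O(\ell^{-1/2})$. The Kusmin–Landau inequality [GK, Theorem 2.1] states that $|\sum e^{i\Xi(k)}|\le C/\lambda$ on any interval where $\Xi'$ is monotone and $\lambda\le|\Xi'|\le\pi$. By partial summation, the terms with $|k-k_0|>L\sqrt\ell$ contribute $O(1/L)$.

The remaining terms form a Riemann sum, of mesh $O(\ell^{-1/2})$, for a truncated Fresnel integral. Letting $L\to\infty$ last, we obtain
$$\mathcal S=\frac{\pi\,e^{i\Xi(k_0)}}{(1-T\cos\theta_c)\sqrt{J_0}}+o(1).$$
Insert this in (6.1). ∎

### 6.2 Proof of Theorem 2

Write $\rho=\int\hat\rho(k)e^{ikx}dk$, and similarly for $\nu$. With $\Omega=2\sin(k/2N)$,
$$f_j(t)=\int e^{ikj/N}\big(\hat\rho\cos\Omega t+i\hat\nu\sin\Omega t\big)\,dk .\tag{6.4}$$
So (S) holds with $M=N+1$, $\lambda_m=C\varepsilon_0/N$ and $\varepsilon=C\varepsilon_0$.

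We have $P'=0$ for $k<0$, and $s|P'|\le C\varepsilon$ for $k>0$. Hence $J=1+o(1)$. Lemma 6 then gives
$$A-o(1)\le r_j(t)\le A+2B+o(1)\qquad(j<m).$$
Choose $\ell_0$ large, and then $\varepsilon_0$ and $\delta_0$ small. Together with (6.3) and (4.8), this proves (4.7) on $[0,N]$. It also shows that $r$ is bounded uniformly in $N$.

Let $f^0$ solve $f^0_{tt}=f^0_{xx}$ with Cauchy data $(\rho,\nu')$. By (6.4), for $0\le t\le3M$,
$$|f_j(t)-f^0(j/N,t/N)|\le C\int\min(1,|k|^3N^{-2})\,(|\hat\rho|+|\hat\nu|)\,dk\le C/N .$$
Since $f^0$ and $\kappa^{-1}$ are Lipschitz, the equation
$$\kappa(1/\dot X)=\kappa(T)+f^0(X,t),\qquad X(0)=0,\tag{6.5}$$
has a unique solution, and it is of class $C^{1,1}$. By (4.3),
$$t_m-t_{m-1}=\kappa^{-1}\big(\kappa(T)+f^0(m/N,t_m/N)\big)+O(1/N)+d_m .$$
This is an Euler scheme for the inverse function of $X$, and its errors have bounded sum by (4.4). Gronwall's inequality gives $|t_m-NX^{-1}(m/N)|\le C$.

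It follows that $H_{\lfloor Nx\rfloor}(Nt)\to1_{x<X(t)}$ in $L^1_{\rm loc}$. We may therefore pass to the weak limit in the linear equation (2.2). Every weak-$*$ limit point satisfies
$$\bar r_{tt}=(\bar r-2\cdot1_{x<X(t)})_{xx}.$$
Its Cauchy data are those of the averaged travelling wave plus $(\rho,\nu')$. This linear problem has a unique solution, so the whole sequence converges.

Extend $X(t)=ct$ to $t<0$. For $x\neq X(t)$ define $t^\sharp<t$ by $|x-X(t^\sharp)|=t-t^\sharp$, and put $P^\sharp=1/\dot X(t^\sharp)$. D'Alembert's formula gives
$$\bar r=\kappa(T)+f^0+\begin{cases}-1/(P^\sharp-1),&x>X(t),\\2-1/(P^\sharp+1),&x<X(t).\end{cases}$$
By (2.5), these two values are close to $-A$ and $A+B$. This proves the first two equations in (1.3). The third follows from (6.5) and (2.7). ∎

### 6.3 Proof of Theorem 3

Fix a nonzero real $\varphi\in C_c^\infty(1,2)$. Put $h=(\log N)/N$ and
$$\rho_j=h\varphi(j/N),\qquad\nu_j=h\varphi\big((j-\tfrac12)/N\big).$$
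These sequences tend to $0$ in $\ell^p$ for every $p>1$.

By (6.4), for $0\le t\le N^2$ we have $f_j(t)=h\varphi((j+t)/N)+O(h/N)$. The time derivative and the first difference of the error are $O(h/N^2)$.

Take $M=\lceil C_1N/h\rceil$, with $C_1$ a large constant. Let $\lambda_m=Ch/N$ for $m\le3N$, and $\lambda_m=Ch/N^2$ otherwise. Then (S) holds for large $N$, with $\varepsilon=O(\sqrt h)$. By (4.3), uniformly in $k$,
$$P'(k)=\frac hN\big(\psi(k/N)+o(1)\big),\qquad\psi(x)=\frac{(1+T)\,\varphi'((1+T)x)}{(\kappa^0)'(T)}.$$

Let $\psi$ attain its positive maximum at $x_1$. Put $k_1=\lfloor Nx_1\rfloor$, and let $\vartheta_1$ be the positive zero of $\phi_{P(k_1)}$. Define $J_0\in(0,1)$ and $s_1$ by
$$BJ_0^{-1/2}=A+B+1,\qquad s_1=(1-J_0)\,\frac{(1-T\cos\theta_c)^2}{\sin^2\theta_c}\,\frac N{h\,\psi(x_1)} .$$
Consider the formal solution at
$$j=\lfloor k_1+s_1\cos\vartheta_1\rfloor,\qquad t=\bar t(k_1)+s_1+O(1).$$
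For $C_1$ large enough, $t<t_M$. We have $j<m$ and $\ell\asymp N/h$, so $\sqrt\ell\ll N\ll\ell$. It follows that
$$J(k)=1-(1-J_0)\frac{\psi(k/N)}{\psi(x_1)}+o(1)\quad\text{on }I,\qquad k_0=k_1+O(1).$$
Thus Lemma 6 applies.

We have $\Xi(k_0)=\Xi(k_1)+o(1)$ and $\partial_t\Xi(k_1)=-2\sin\vartheta(k_1)$. So a bounded change of $t$ makes $\cos\Xi(k_0)=1+o(1)$. Then $r_j(t)=-1+o(1)$, and (4.7) fails for small $\delta$ and large $N$.

By (4.8) and (6.3), condition (4.7) cannot fail near the interface or ahead of it. The formal solution is the true solution up to the first failure of (4.7). At that time, a bond behind the interface has returned to the value $\delta$. ∎

## References

[AK] R. Abeyaratne, J. K. Knowles, Kinetic relations and the propagation of phase boundaries in solids, *Arch. Rational Mech. Anal.* 114 (1991), 119–154.

[Ca] A. Carpio, Nonlinear stability of oscillatory wave fronts in chains of coupled oscillators, arXiv:nlin/0404044.

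[FP] G. Friesecke, R. L. Pego, Solitary waves on Fermi–Pasta–Ulam lattices I–IV, *Nonlinearity* 12 (1999), 15 (2002), 17 (2004).

[GK] S. W. Graham, G. Kolesnik, *Van der Corput's Method of Exponential Sums*, Cambridge University Press, 1991.

[HH1] M. Helmers, M. Herrmann, Interface dynamics in discrete forward-backward diffusion equations, arXiv:1304.1693.

[HH2] M. Helmers, M. Herrmann, Hysteresis and phase transitions in a lattice regularization of an ill-posed forward-backward diffusion equation, arXiv:1610.05447.

[HMSZ] M. Herrmann, K. Matthies, H. Schwetlick, J. Zimmer, Subsonic phase transition waves in bistable lattice models with small spinodal region, arXiv:1206.0268.

[SCC] L. Slepyan, A. Cherkaev, E. Cherkaev, Transition waves in bistable structures II, *J. Mech. Phys. Solids* 53 (2005), 407–436.

[St] E. M. Stein, *Harmonic Analysis*, Princeton University Press, 1993.

[SZ1] H. Schwetlick, J. Zimmer, Existence of dynamic phase transitions in a one-dimensional lattice model with piecewise quadratic interaction potential, *SIAM J. Math. Anal.* 41 (2009), 1231–1271.

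[SZ2] H. Schwetlick, J. Zimmer, Kinetic relations for a lattice model of phase transitions, *Arch. Ration. Mech. Anal.* 206 (2012), 707–724.

[TV1] L. Truskinovsky, A. Vainchtein, Kinetics of martensitic phase transitions: lattice model, *SIAM J. Appl. Math.* 66 (2005), 533–553.

[TV2] L. Truskinovsky, A. Vainchtein, Beyond kinetic relations, arXiv:0905.2450.
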